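# Cantor Spectrum on Strips and the Number of Frequencies

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that on a strip of width $m$, the Schrödinger operator with a generic continuous quasi-periodic potential of $d$ frequencies has Cantor spectrum if and only if $d\le 3$ or $m\le 2$. In the remaining cases there are open sets of arbitrarily small potentials whose spectra contain a common interval. This settles the extension to strips of a theorem of Avila, Bochi and Damanik, who treated $m=1$. Both assertions come from a topological description of the symplectic cocycles that are limits of uniformly hyperbolic ones.

## 1. Introduction

### 1.1. Statement of the result

Let $T$ be a minimal homeomorphism of an infinite compact metric space $X$, and let $m\ge1$. Write $D$ for the $m\times m$ matrix with ones next to the diagonal and zeros elsewhere. A function $f\in C(X,\mathbb R^m)$ and a point $x\in X$ determine the operator
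$$
(H_{f,x}\psi)(n)=\psi(n+1)+\psi(n-1)+\big(D+\operatorname{diag} f(T^nx)\big)\psi(n)
$$
on $\ell^2(\mathbb Z,\mathbb C^m)$. This is the Laplacian of the strip $\mathbb Z\times\{1,\dots,m\}$ plus a real scalar potential. By minimality, its spectrum $\Sigma_f$ does not depend on $x$. When $T$ is a translation of $\mathbb T^d$, the potential is *quasi-periodic with $d$ frequencies*. All function spaces carry the uniform topology.

For $m=1$, it is shown in [ABD1] that $\Sigma_f$ is a Cantor set for generic $f$, whatever the number of frequencies. So the intervals found in the spectra of analytic multi-frequency potentials [GSV] can be destroyed by uniformly small perturbations. That theorem was sharpened in [ABD2] and extended to Jacobi and CMV matrices in [DL], always by way of $2\times2$ cocycles.

On strips there is a gap labelling theorem [LW], and it permits a dense set of labels, just as for $m=1$. To our knowledge it has remained open, for every $m\ge2$, whether the gaps are generically dense. The answer depends on both $d$ and $m$:

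**Main Theorem 1.1.** *Let $T$ be a minimal translation of $\mathbb T^d$.*

*(a) If $d\le3$ or $m\le2$, then $\Sigma_f$ is a Cantor set for every $f$ in a residual subset of $C(\mathbb T^d,\mathbb R^m)$.*

*(b) If $d\ge4$ and $m\ge3$, then every neighborhood of $f=0$ contains a nonempty open set $\mathcal O$ such that, for some $\eta>0$, we have $[-\eta,\eta]\subset\Sigma_f$ for all $f\in\mathcal O$.*

No arithmetic condition is placed on the frequencies. Being open, $\mathcal O$ contains trigonometric polynomials. We do not address which individual labels correspond to open gaps in case (a).

### 1.2. Limits of uniformly hyperbolic cocycles

A *symplectic cocycle* is a continuous map $A\colon X\to\mathrm{Sp}(2m,\mathbb R)$, with iterates $A^n(x)=A(T^{n-1}x)\cdots A(x)$. We also consider automorphisms of symplectic vector bundles that cover $T$. The cocycles $A(x)$ and $C(Tx)A(x)C(x)^{-1}$, with $C$ continuous and symplectic, are *conjugate*.

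A continuous invariant splitting $\mathbb F_1\oplus\mathbb F_2$ into nonzero bundles is *dominated*, of *index* $\dim\mathbb F_1$, if
$$\|A^n|\mathbb F_2(x)\|\cdot\|(A^n|\mathbb F_1(x))^{-1}\|$$
tends to zero exponentially and uniformly in $x$. We call $A$ *uniformly hyperbolic* if it has such a splitting with $\mathbb F_1$ uniformly expanded and $\mathbb F_2$ uniformly contracted. This is an open condition, invariant under conjugacy.

Let $i$ be the largest index of domination that does not exceed $m$, or $0$ if there is none. It determines an invariant splitting
$$
X\times\mathbb R^{2m}=\mathbb E^u\oplus\mathbb E^c\oplus\mathbb E^s,\qquad \dim\mathbb E^u=\dim\mathbb E^s=i .\tag{1.1}
$$
The bundle $\mathbb E^c$ is symplectic, and we call it the *center* of $A$.

The *mapping torus* of an invariant bundle $\mathbb E$ is the vector bundle
$$
\widehat{\mathbb E}=\mathbb E\times[0,1]\,/\,(v,1)\sim(Av,0)\qquad\text{over}\qquad \widehat X=X\times[0,1]\,/\,(x,1)\sim(Tx,0).
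$$
We say that $A$ is *obstructed* if $\widehat{\mathbb E^c}$ has no Lagrangian subbundle. If the center is zero, then $A$ is uniformly hyperbolic and counts as unobstructed.

Call $T$ *admissible* if it is a minimal, uniquely ergodic diffeomorphism of a closed connected manifold and has an irrational circle rotation as a factor. Minimal translations and skew-shifts are admissible.

**Theorem 1.2.** *Over an admissible base, a symplectic cocycle is a limit of uniformly hyperbolic symplectic cocycles if and only if it is not obstructed.*

The closest earlier results are the case $m=1$ in [ABD1, ABD2] and Bochi's theorem [B2] on approximating general linear cocycles by dominated ones. Topological obstructions to domination over higher-dimensional tori also appear in [DK]. The obstruction here lives in the center bundle, and it can occur for cocycles that are homotopic to a constant.

### 1.3. Applications

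The equation $H_{f,x}\psi=E\psi$ is governed by the symplectic cocycle
$$
A_{f,E}(x)=S\big(f(x)-(E,\dots,E)\big),\qquad S(v)=\begin{pmatrix}-D-\operatorname{diag}v&-I\\ I&0\end{pmatrix}.
$$
Johnson's theorem [J], in its version for strips [HP], states that
$$
E\notin\Sigma_f\iff A_{f,E}\text{ is uniformly hyperbolic}.\tag{1.2}
$$
Generically, obstructed energies account for all intervals in the spectrum:

**Theorem 1.3.** *Let $T$ be admissible. For generic $f\in C(X,\mathbb R^m)$, the energies $E$ for which $A_{f,E}$ is obstructed form an open and dense subset of the interior of $\Sigma_f$.*

**Corollary 1.4.** *Over a minimal translation of $\mathbb T^d$, uniform hyperbolicity is dense among the $\mathrm{Sp}(2m,\mathbb R)$-cocycles homotopic to a constant if and only if $d\le3$ or $m\le2$.*

### 1.4. Comments on the proof and organization of the paper

The analytic step comes from Bochi's work [B1] on generic cocycles over a minimal base, which builds on [BV2]. He measures the distortion of a product by the area under the concave graph of its exterior growth rates. He then lowers this area by a definite factor with one short perturbation, placed where the two sides of the product have equal singular value gaps.

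We need more than a decrease. A perturbation may create a new dominated splitting with an obstructed center, and §6 shows that this can happen arbitrarily close to the identity. We therefore apply Bochi's argument to products that are already optimally perturbed. This shows that the optimal growth rate is zero, so the whole center can be treated at once.

We then make the center unitary, following [BN], and find an almost invariant Lagrangian subbundle using [B2]. The passage from cocycles to potentials follows the scheme of [ABD1]. The thresholds in the Main Theorem come from the topology of vector bundles over tori.

In §2 we reduce Theorem 1.2 to two lemmas. Orbit segments are treated in §3, and the two lemmas are proved in §4. In §5 we prove Theorem 1.3, and in §6 the Main Theorem.

## 2. Initial considerations

### 2.1. The center bundle

We use the following standard facts about symplectic cocycles; see [BV1].

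- If $i\le m$ is an index of domination, so is $2m-i$, and these two indices give a splitting as in (1.1).
- The bundle $\mathbb E^u$ is uniformly expanded and $\mathbb E^s$ is uniformly contracted. Both are isotropic, and $\mathbb E^c$ is the symplectic orthogonal of their sum.
- Dominated splittings persist under perturbation and vary continuously. Splittings of different indices are nested.

Since $i$ is maximal in (1.1), the restriction $A|\mathbb E^c$ has no dominated splitting. A symplectic perturbation of this restriction, extended by $A$ on $\mathbb E^u\oplus\mathbb E^s$, is a symplectic perturbation of $A$. If it is uniformly hyperbolic on $\mathbb E^c$, it is uniformly hyperbolic.

### 2.2. Mapping tori

The symplectic bundle $\widehat{\mathbb E}$ is unchanged, up to isomorphism, by conjugacies and homotopies of the automorphism. A Lagrangian subbundle of $\widehat{\mathbb E}$ amounts to a path $(\Lambda_t)_{t\in[0,1]}$ of Lagrangian subbundles of $\mathbb E$ such that
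$$
A(x)\Lambda_1(x)=\Lambda_0(Tx).\tag{2.1}
$$

Every symplectic bundle has a compatible Hermitian structure, unique up to homotopy. It has a Lagrangian subbundle if and only if, as a complex bundle, it is the complexification of a real bundle.

**Proposition 2.1.** *An obstructed cocycle is not a limit of uniformly hyperbolic ones.*

*Proof.* Suppose $B$ is uniformly hyperbolic and close to $A$. Join $A$ to $B$ by a short path of symplectic cocycles, and continue the splitting (1.1) along it. The mapping tori of the middle bundles $\mathbb E^c_A$ and $\mathbb E^c_B$ are then isomorphic.

The expanded bundle $\mathbb F_1$ of $B$ is Lagrangian, and $\mathbb E^u_B\subset\mathbb F_1\subset\mathbb E^u_B\oplus\mathbb E^c_B$. Hence $\mathbb F_1\cap\mathbb E^c_B$ is an invariant Lagrangian subbundle of $\mathbb E^c_B$. So $A$ is not obstructed. ∎

### 2.3. Setting up the proof

In the next two lemmas, $T$ is admissible and $\mathbb E$ is a nonzero symplectic bundle over $X$.

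**Lemma 2.2.** *A symplectic automorphism of $\mathbb E$ without dominated splitting is a limit of symplectic automorphisms, each of which is unitary for some compatible Hermitian structure.*

**Lemma 2.3.** *A unitary automorphism of $\mathbb E$ whose mapping torus has a Lagrangian subbundle is a limit of uniformly hyperbolic symplectic automorphisms.*

*Proof of Theorem 1.2, assuming the lemmas.* One direction is Proposition 2.1. Conversely, let $A$ be unobstructed, with nonzero center. By Lemma 2.2, we can perturb $A|\mathbb E^c$ to a unitary automorphism. A small perturbation does not change the mapping torus, so Lemma 2.3 applies. We conclude by §2.1. ∎

## 3. Suppressing growth along segments of orbit

In this section $T$ is any minimal homeomorphism. Let $A$ be a symplectic automorphism of a bundle $\mathbb E$ of real rank $r$, and fix a compatible Hermitian structure.

An *$\varepsilon$-perturbation of length $n$ at $x$* is a sequence
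$$
L_j=A(T^jx)\exp\xi_j,\qquad \xi_j\in\mathfrak{sp}(\mathbb E(T^jx)),\quad\|\xi_j\|\le\varepsilon,\quad 0\le j<n.
$$
Its *product* is $L_{n-1}\cdots L_0$.

**Main Lemma 3.1.** *Suppose that $A$ has no dominated splitting, and let $\varepsilon,\delta>0$. If $n$ is large enough, then at every $x\in X$ there is an $\varepsilon$-perturbation of length $n$ whose product has norm less than $e^{\delta n}$.*

### 3.1. Preliminary lemmas

For a linear map $L$ between fibers, with $|\det L|=1$, let $\sigma_j(L)=\log\|\wedge^jL\|$. These functions are nonnegative and subadditive, and $\sigma_0=\sigma_r=0$. Put
$$
\zeta=\sum_{j=1}^{r-1}\sigma_j,\qquad \gamma_i=2\sigma_i-\sigma_{i-1}-\sigma_{i+1}.
$$
Thus $\zeta$ is the area function of [B1], and $\gamma_i\ge0$ is the gap between the logarithms of the $i$-th and $(i+1)$-th singular values. Summation by parts gives $\zeta=\frac12\sum_i i(r-i)\gamma_i$. Therefore
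$$
\max_i\gamma_i\ge b\,\zeta,\qquad\text{where } b=r^{-3}.\tag{3.1}
$$

**Lemma 3.2** ([B1, Lemma 3.7]). *Given $P$, $Q$ and $1\le i<r$, there are an $i$-dimensional subspace $F_1$ of the target of $P$ and an $(r-i)$-dimensional subspace $F_2$ of the domain of $Q$ with the following property. If $R$ is invertible and $R(F_1)\cap F_2\ne\{0\}$, then*
$$
\sigma_i(QRP)\le\sigma_i(P)+\sigma_i(Q)-\min\{\gamma_i(P),\gamma_i(Q)\}+c_r\max\{1,\log\|R\|\},
$$
*where $c_r$ depends only on $r$.*

**Lemma 3.3.** *Suppose that $A$ has no dominated splitting of index $i$, and let $\varepsilon>0$. There are an integer $\ell_i$ and a nonempty open set $W_i\subset X$ with the following property. Let $x\in W_i$, and let $F_1\subset\mathbb E(x)$ and $F_2\subset\mathbb E(T^{\ell_i}x)$ have dimensions $i$ and $r-i$. Then some $\varepsilon$-perturbation of length $\ell_i$ at $x$ has a product $R$ with $R(F_1)\cap F_2\ne\{0\}$.*

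*Proof.* For linear maps $L_j'$ with $\|L'_j-A(T^jx)\|<\varepsilon'$, not required to be symplectic, this is [B1, Lemma 3.3]. Apply that lemma with $\varepsilon'\ll\varepsilon$. We obtain nonzero vectors $v_{j+1}=L_j'v_j$ with $v_0\in F_1$ and $v_{\ell_i}\in F_2$.

The angle between $v_j$ and $A(T^jx)^{-1}v_{j+1}$ is $O(\varepsilon')$. The unitary group acts transitively on the sphere, so there is a skew-Hermitian $\xi_j$ of norm at most $\varepsilon$ whose exponential takes the first direction to the second. These $\xi_j$ define the required perturbation. ∎

### 3.2. Proof of the Main Lemma

The plan is to perturb a long segment optimally on blocks of fixed length, and then overwrite one short window using Lemma 3.3. If the optimal rate were positive, this would improve it.

Fix $\varepsilon$. Let $\phi_n(x)$ be the least value of $\zeta$ on products of $\varepsilon$-perturbations of length $n$ at $x$. The sequence $\sup_x\phi_n(x)$ is subadditive, so
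$$
Z=\lim_{n\to\infty}\frac1n\sup_x\phi_n(x)
$$
exists. Since $\log\|L\|\le\zeta(L)$, it suffices to prove that $Z=0$.

Set $a=3/(3+b)<1$, and let $\eta>0$. Choose $N$ with $\sup_x\phi_N(x)\le(Z+\eta)N$. Below, $O(1)$ denotes quantities bounded independently of $x$ and $n$.

Given $x$ and a large $n$, perturb optimally on consecutive blocks of length $N$, leaving the last incomplete block alone. The resulting sequence satisfies
$$
\zeta(L_{t-1}\cdots L_s)\le(Z+\eta)(t-s)+O(1)\qquad(0\le s\le t\le n).\tag{3.2}
$$
Let $M=L_{n-1}\cdots L_0$. We claim that
$$
\phi_n(x)\le\big(aZ+\tfrac32\eta\big)n+O(1).\tag{3.3}
$$
This is clear if $\zeta(M)\le aZn$, so assume the opposite. By (3.1), choose $i$ with $\gamma_i(M)\ge b\,\zeta(M)$.

The function
$$t\mapsto\gamma_i(L_{t-1}\cdots L_0)-\gamma_i(L_{n-1}\cdots L_t)$$
has bounded increments and takes opposite values at $t=0$ and $t=n$. By minimality, every orbit visits $W_i$ with bounded gaps. Hence there is $t\in[0,n-\ell_i]$ such that $T^tx\in W_i$ and the products
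$$P=L_{t-1}\cdots L_0,\qquad Q=L_{n-1}\cdots L_{t+\ell_i}$$
satisfy
$$
|\gamma_i(P)-\gamma_i(Q)|=O(1).\tag{3.4}
$$

Put $\Delta_j=\sigma_j(P)+\sigma_j(Q)-\sigma_j(M)$. Subadditivity and (3.2) give
$$
\Delta_j\ge-O(1),\qquad\sum_j\Delta_j\le(Z+\eta)n-\zeta(M)+O(1).
$$
Consequently,
$$
\begin{aligned}
\gamma_i(P)+\gamma_i(Q)&=\gamma_i(M)+2\Delta_i-\Delta_{i-1}-\Delta_{i+1}\\
&\ge\gamma_i(M)-\textstyle\sum_j\Delta_j-O(1)\\
&\ge\big((1+b)a-1\big)Zn-\eta n-O(1).
\end{aligned}
$$
Since $(1+b)a-1=2(1-a)$, estimate (3.4) yields
$$
\min\{\gamma_i(P),\gamma_i(Q)\}\ge(1-a)Zn-\tfrac12\eta n-O(1).
$$

Take the subspaces that Lemma 3.2 associates to $P$ and $Q$. Replace $L_t,\dots,L_{t+\ell_i-1}$ by the perturbation that Lemma 3.3 provides for these subspaces, with product $R$. The new sequence is again an $\varepsilon$-perturbation of $A$.

Use Lemma 3.2 for $\sigma_i$ and subadditivity for the other $\sigma_j$. Together with (3.2), this gives
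$$
\begin{aligned}
\zeta(QRP)&\le\zeta(P)+\zeta(Q)-\min\{\gamma_i(P),\gamma_i(Q)\}+O(1)\\
&\le\big(aZ+\tfrac32\eta\big)n+O(1).
\end{aligned}
$$
This proves (3.3). Letting $n\to\infty$ and then $\eta\to0$, we get $Z\le aZ$, so $Z=0$. ∎

## 4. From segments to hyperbolic cocycles

Now $T$ is admissible, and $\mu$ is its invariant probability.

### 4.1. Proof of Lemma 2.2

Fix $\varepsilon\in(0,1)$. We first show that for every $\delta>0$ there are a continuous section $\xi$ of $\mathfrak{sp}(\mathbb E)$ with $\|\xi\|\le\varepsilon$ and a constant $K$ such that $B=A\exp\xi$ satisfies
$$
\|B^n(x)\|\le Ke^{\delta|n|/2}\qquad(x\in X,\ n\in\mathbb Z).\tag{4.1}
$$

Take $\delta'\ll\delta$, and let $N$ be a length given by the Main Lemma for $\varepsilon$ and $\delta'$. The conclusion of that lemma is a strict inequality, so a perturbation chosen at one point extends to nearby points. By compactness, the perturbations can be chosen to depend measurably on $x$.

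Take a Rokhlin tower of height $N$ and measure greater than $1-\delta'$. Use these perturbations along its columns, and put $\xi=0$ elsewhere. By the ergodic theorem, the resulting measurable automorphism has top Lyapunov exponent $O(\delta')$, with a constant depending only on $A$. Hence for some $n$,
$$
\frac1n\int\log\|B^n\|\,d\mu<\frac\delta2 .
$$

By Lusin's theorem, we can replace $\xi$ by a continuous section of norm at most $\varepsilon$ and keep this inequality. Over a uniquely ergodic base, Furman's theorem [F] states that
$$\lim_n\frac1n\sup_x\log\|B^n(x)\|=\inf_n\frac1n\int\log\|B^n\|\,d\mu .$$
A symplectic map and its inverse have the same norm, so (4.1) follows.

Next we correct $B$, in the manner of [BN]. The continuous field of quadratic forms
$$
q_x(v)=\sum_{n\in\mathbb Z}e^{-2\delta|n|}\|B^n(x)v\|^2
$$
satisfies
$$
e^{-2\delta}q_x\le q_{Tx}\circ B(x)\le e^{2\delta}q_x.\tag{4.2}
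$$
Let $\omega$ be the symplectic form. The dual forms $q_x^\vee(v)=\sup\{\omega(v,w)^2:q_x(w)\le1\}$ also satisfy (4.2).

Let $p_x$ be the geometric mean of $q_x$ and $q_x^\vee$. The geometric mean of positive forms is continuous, symmetric, monotone and homogeneous, and it commutes with changes of variables and with duality [Bh, Ch. 4]. Hence $p$ satisfies (4.2) and $p^\vee=p$. The last equality says that $p$ is the metric of a compatible Hermitian structure.

Using the original metric, represent $p_x$ and $p_{Tx}\circ B(x)$ by positive symplectic operators $P_1$ and $P_2$. Put
$$J(x)=P_2^{-1/2}P_1^{1/2}.$$
This operator is symplectic and continuous in $x$. It satisfies $J^{\mathsf T}P_2J=P_1$, so $BJ$ preserves $p$.

By (4.2), $\|J^{\pm1}\|\le e^\delta$. Also, $J$ has positive eigenvalues, being a product of two positive operators. The only orthogonal matrix with positive eigenvalues is the identity. So, by compactness, $J\to I$ uniformly as $\delta\to0$. Since $\varepsilon$ was arbitrary, the lemma follows. ∎

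### 4.2. Proof of Lemma 2.3

We use Bochi's theorem on almost invariant sections.

**Theorem 4.1** ([B2]). *Let $T$ be a minimal diffeomorphism of a closed manifold $X$. Let $\mathcal Z\to X$ be a bundle whose fiber is a closed connected Riemannian manifold with finite fundamental group, and whose structure group acts by isometries. Let $g\colon\mathcal Z\to\mathcal Z$ cover $T$ and be isometric on fibers.*

*Suppose that some section $s$ is homotopic, through sections, to $g\circ s\circ T^{-1}$. Then for every $\varepsilon>0$ there is a section $s'$ with $\operatorname{dist}\big(g(s'(x)),s'(Tx)\big)<\varepsilon$ for all $x$.*

The Lagrangian Grassmannian has infinite fundamental group, so we first remove a phase.

Let $U$ be the given automorphism, and let $k$ be the complex rank of $\mathbb E$. Let $(\Lambda_t)$ satisfy (2.1) for $U$. Any Lagrangian subspace of $\mathbb E(x)$ has the form $u\Lambda_0(x)$ with $u$ unitary. The number $(\det u)^2$ depends only on the subspace, and we call it the *phase*.

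Let $\mathcal Z$ be the bundle of Lagrangian subspaces of phase $1$. Its fiber is $\mathrm{SU}(k)/\mathrm{SO}(k)$, which is compact, connected and simply connected.

Write the phase of $\Lambda_t(x)$ as $e^{2ki\theta_t(x)}$, with $\theta_t(x)$ real and continuous and $\theta_0=0$. Then $\Lambda_t'=e^{-i\theta_t}\Lambda_t$ is a path of sections of $\mathcal Z$. The automorphism $U'=e^{i\theta_1}U$ takes $\Lambda_1'$ to $\Lambda_0'=\Lambda_0$. It follows that $U'$ preserves $\mathcal Z$ and that $\Lambda_0$ is invariant up to homotopy.

By Theorem 4.1, there is a Lagrangian subbundle $\Lambda$ such that $U'(x)\Lambda(x)$ is uniformly as close as we wish to $\Lambda(Tx)$. If $k=1$, we simply take $\Lambda=\Lambda_0$.

By unique ergodicity, $\theta_1$ is a uniform limit of functions $\int\theta_1\,d\mu+h\circ T-h$ with $h$ continuous. By admissibility, there is a continuous $\chi\colon X\to S^1$ with $\chi\circ T=e^{2\pi i\beta}\chi$ and $\beta$ irrational. For suitable $h$ and $j\in\mathbb Z$, the function $\varphi=e^{-ih}\chi^j$ therefore makes $(\varphi\circ T)/\varphi$ uniformly close to $e^{-i\theta_1}$. Hence $\widetilde\Lambda=\varphi\Lambda$ is almost invariant under $U$.

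Two nearby Lagrangian subspaces, with complex conjugations $c$ and $c'$, are related by the unitary map $(c'c)^{1/2}$. This map takes the first subspace to the second, depends continuously on them, and is close to the identity. So a small unitary perturbation of $U$ leaves $\widetilde\Lambda$ invariant, and hence also $i\widetilde\Lambda$.

Finally, compose with the symplectic map that multiplies $\widetilde\Lambda$ by $e^\tau$ and $i\widetilde\Lambda$ by $e^{-\tau}$. For every $\tau>0$ the result is uniformly hyperbolic. ∎

## 5. Realizing the perturbations by potentials

Let $N=2m^2+1$, and define the polynomial map
$$
\Pi\colon(\mathbb R^m)^N\to\mathrm{Sp}(2m,\mathbb R),\qquad\Pi(v_0,\dots,v_{N-1})=S(v_{N-1})\cdots S(v_0).
$$

**Lemma 5.1.** *There are arbitrarily small $c\in\mathbb R^m$ such that $\Pi$ is a submersion at $(c,\dots,c)$ and $S(c)$ is symplectically conjugate to a diagonal unitary matrix. In particular, $\Pi$ is a submersion on an open dense set.*

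*Proof.* Identify $\mathbb R^{2m}$ with the space of solutions $\psi$ of the difference equation at energy $0$. Direct differentiation shows that $\Pi^{-1}\,\partial\Pi/\partial v_n(i)$ is the Hamiltonian matrix of the quadratic form $\pm\frac12\psi(n,i)^2$. So $\Pi$ is a submersion exactly when the forms $\psi(n,i)^2$, for $0\le n<N$ and $1\le i\le m$, span all quadratic forms.

The Jacobi matrix $D+\operatorname{diag}c$ has simple eigenvalues $\lambda_j$, and its orthonormal eigenvectors satisfy $\phi_j(1)\ne0$. For small $c$ we can write $\lambda_j=-2\cos\kappa_j$ with $\kappa_j\in(0,\pi)$. Then $S(c)$ is a direct sum of elliptic $2\times2$ blocks, and so it is conjugate to a diagonal unitary matrix.

The coefficients of the characteristic polynomial of $D+\operatorname{diag}c$ are polynomials in $c$. Up to sign, their leading homogeneous parts are the elementary symmetric polynomials, so their Jacobian does not vanish identically. Hence the matrix
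$$\big(\partial\lambda_j/\partial c_i\big)=\big(\phi_j(i)^2\big)$$
is invertible for an open dense set of $c$. There the map $c\mapsto(\kappa_j)$ is a local diffeomorphism, so we can also arrange that $\kappa_1,\dots,\kappa_m,\pi$ are rationally independent.

The real solutions are
$$
\psi(n)=\sum_j\big(a_je^{in\kappa_j}+\bar a_je^{-in\kappa_j}\big)\phi_j,\qquad a_j\in\mathbb C.
$$
As a function of $n$, the form $\psi(n,i)^2$ is a combination of $N$ distinct exponentials. By the Vandermonde determinant, the complex span of these forms contains the coefficient of each exponential.

The nonzero frequencies, with $i=1$, give all monomials $a_ja_l$ and $\bar a_j\bar a_l$, and all $a_j\bar a_l$ with $j\ne l$. The zero frequency gives the forms $\sum_j\phi_j(i)^2|a_j|^2$, and hence each $|a_j|^2$. So $\Pi$ is a submersion at $(c,\dots,c)$.

The last assertion follows because $\Pi$ is polynomial. ∎

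**Lemma 5.2.** *Suppose that, for some $x_0$, the map $\Pi$ is a submersion at $\big(f(T^nx_0)-(E,\dots,E)\big)_{0\le n<N}$. Then every symplectic cocycle $B$ close enough to $A=A_{f,E}$ is conjugate to some $A_{f',E}$, where $f'\to f$ as $B\to A$.*

*Proof.* Subtracting a constant from $f$, we may assume $E=0$. Choose a small open neighborhood $Y$ of $x_0$ such that $\overline Y,\dots,T^N\overline Y$ are disjoint. By the implicit function theorem, there is a continuous map $v(x,g)\in(\mathbb R^m)^N$, defined for $x\in\overline Y$ and $g$ near $I$, such that
$$
\Pi(v(x,g))=A^N(x)g,\qquad v(x,I)=\big(f(T^nx)\big)_{0\le n<N}.
$$

We first concentrate the perturbation in $Y$. Let $\rho\colon X\to[0,1]$ be continuous, supported in $Y$, and equal to $1$ near $x_0$. Define $C_0=I$ and
$$
C_{j+1}(Tx)=\big[B(x)C_j(x)A(x)^{-1}\big]^{1-\rho(x)},
$$
where powers are taken by means of the logarithm near $I$.

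By minimality, every backward orbit meets $\{\rho=1\}$ within a bounded time. So the sequence $C_j$ is constant after a number of steps that does not depend on $B$. Its final value $C$ is well defined for $B$ near $A$, and tends to $I$ as $B\to A$.

The conjugate cocycle $B'(x)=C(Tx)^{-1}B(x)C(x)$ equals $A(x)$ wherever $\rho(x)=0$. Thus $B'=Ag$, where $g$ is close to $I$ and equals $I$ off the support of $\rho$.

Put $f'(T^nx)=v_n(x,g(x))$ for $x\in Y$ and $0\le n<N$, and $f'=f$ elsewhere. This function is continuous. The cocycles $A'=A_{f',0}$ and $B'$ agree outside these $N$ levels, and their $N$-th iterates agree on $Y$.

A conjugacy between them is given by $A'^{\,n}(x)B'^{\,n}(x)^{-1}$ at $T^nx$, for $x\in Y$ and $0\le n\le N$, and by $I$ elsewhere. ∎

*Proof of Theorem 1.3.* By Theorem 1.2, the obstructed cocycles form the complement of the closure of the uniformly hyperbolic ones. So they form an open set. Hence, for each $E$, the set
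$$
\mathcal R_E=\{f:\ A_{f,E}\text{ is uniformly hyperbolic or obstructed}\}
$$
is open.

It is also dense. By Lemma 5.1, a small change of any $f$ near a finite piece of orbit makes Lemma 5.2 applicable. If $A_{f,E}$ is then obstructed, we are done. Otherwise Theorem 1.2 and Lemma 5.2 give a nearby $f'$ for which $A_{f',E}$ is uniformly hyperbolic.

Let $f\in\bigcap_{E\in\mathbb Q}\mathcal R_E$. By (1.2), the obstructed energies form an open subset of $\Sigma_f$ that contains all its rational points. This subset is therefore dense in the interior of $\Sigma_f$. ∎

## 6. Bundles over tori

From now on $T$ is a minimal translation $x\mapsto x+\alpha$ of $\mathbb T^d$. The map $(x,t)\mapsto(x+t\alpha,t)$ identifies $\widehat X$ with $\mathbb T^{d+1}$. The cohomology of a torus is an exterior algebra on classes of degree one. In particular it has no torsion, and modulo $2$ the square of every class of positive degree vanishes.

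### 6.1. Few frequencies or narrow strips

**Lemma 6.1.** *If $d\le3$ or $m\le2$, then no cocycle homotopic to a constant is obstructed.*

*Proof.* Let $\mathcal C=\widehat{\mathbb E^c}$, of complex rank $k\ge1$, and let $\mathcal U=\widehat{\mathbb E^u}$. The cocycle is homotopic to the identity, so the mapping torus of the whole bundle is trivial. Since $\mathcal U$ is Lagrangian in $\widehat{\mathbb E^u}\oplus\widehat{\mathbb E^s}$, we conclude that
$$
\mathcal C\oplus(\mathcal U\otimes\mathbb C)\quad\text{is trivial.}
$$

The first Chern class of a complexification is $2$-torsion, so it vanishes here. Hence $c_1(\mathcal C)=0$. If $k=1$ or $k=m$, then $\mathcal C$ is trivial. This settles the case $m\le2$.

Now let $d\le3$ and $k\ge2$. Over a complex of dimension at most $4$, complex bundles of rank $k\ge2$ are classified by $c_1$ and $c_2$. For $d\le2$ it follows that $\mathcal C$ is trivial.

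For $d=3$ we have
$$
c_2(\mathcal C)=-c_2(\mathcal U\otimes\mathbb C)\equiv w_2(\mathcal U)^2=0\pmod 2.
$$
So, in terms of the standard generators $y_j$ of $H^1(\mathbb T^4;\mathbb Z)$, there is an integer $n$ such that
$$c_2(\mathcal C)=-2n\,y_1y_2y_3y_4=-(y_1y_2+n\,y_3y_4)^2.$$

Let $\mathcal N$ be the complex line bundle with $c_1(\mathcal N)=y_1y_2+n\,y_3y_4$. Comparing Chern classes gives
$$
\mathcal C\cong\mathcal N\oplus\overline{\mathcal N}\oplus\mathbb C^{k-2}\cong(\mathcal N_{\mathbb R}\oplus\mathbb R^{k-2})\otimes\mathbb C .
$$
Thus $\mathcal C$ has a Lagrangian subbundle. ∎

*Proof of Main Theorem 1.1(a).* Each $A_{f,E}$ is homotopic to a constant, by scaling $f$ to $0$. By Lemma 6.1 and Theorem 1.3, the compact set $\Sigma_f$ has empty interior for generic $f$.

It has no isolated points, for the usual reason. The spectral projection of an isolated point would be nonzero and of rank at most $2m$ for every $x$. By translation covariance, however, the integral of its trace over $x$ is either $0$ or $\infty$. ∎

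### 6.2. An obstructed center

Let $B^4$ be the closed $4$-ball, and let $g\colon(B^4,\partial B^4)\to(\mathrm{SU}(2),I)$ represent the nonzero element of $\pi_4(S^3)=\mathbb Z/2$. Given an embedding $B^4\subset\mathbb T^4$, extend $g$ by $I$ to a map $G\colon\mathbb T^4\to\mathrm{SU}(2)$.

Let $\mathcal G$ be the bundle over $\mathbb T^5=\mathbb T^4\times S^1$ obtained from $\mathbb T^4\times[0,1]\times\mathbb C^2$ by gluing the two ends with $G$.

**Lemma 6.2.** *The bundle $\mathcal G$ is not the complexification of a real bundle.*

*Proof.* We first check that $\mathcal G$ is nontrivial. A trivialization would give a path of maps $h_t\colon\mathbb T^4\to\mathrm U(2)$ with $G=h_0h_1^{-1}$. Then $G$ would be null-homotopic in $\mathrm U(2)$, and hence in its retract $\mathrm{SU}(2)$.

Now $G$ is the composition of $g$ with the map $\mathbb T^4\to S^4$ that collapses the complement of the ball. The suspension of a torus is homotopy equivalent to a wedge of spheres, and the suspension of this collapse has a right homotopy inverse. Since $\mathrm{SU}(2)$ is a loop space up to homotopy, the induced map
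$$\pi_4(\mathrm{SU}(2))\to[\mathbb T^4,\mathrm{SU}(2)]$$
is injective. So $G$ is not null-homotopic, and $\mathcal G$ is nontrivial.

Notice also that $\mathcal G$ is pulled back from $S^5$, so $c_2(\mathcal G)=0$.

Suppose that $\mathcal G\cong\mathcal L\otimes\mathbb C$ for a real plane bundle $\mathcal L$. Plane bundles are classified by $w_1$ together with the Euler class $e$, taken with coefficients twisted by $w_1$. We claim that $\mathcal L$ is pulled back from $\mathbb T^2$.

- If $w_1=0$, then $e^2=-c_2(\mathcal G)=0$. By the normal form of integral alternating forms, $e$ is a product of two integral classes of degree one. These two classes define a map $\mathbb T^5\to\mathbb T^2$ from which $e$ is pulled back.

- If $w_1\ne0$, choose coordinates $\mathbb T^5=S^1\times\mathbb T^4$ in which $w_1$ comes from the first factor. The twisted cohomology of that circle is $0$ in degree zero and $\mathbb Z/2$ in degree one. By the Künneth formula, $e$ is the product of the generator of this $\mathbb Z/2$ with a class in $H^1(\mathbb T^4;\mathbb Z)$. So $w_1$ and $e$ are both pulled back by a map $S^1\times\mathbb T^4\to S^1\times S^1$.

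This proves the claim. A complexified bundle over $\mathbb T^2$ has $c_1=0$ and is therefore trivial. Thus $\mathcal G$ is trivial, a contradiction. ∎

**Lemma 6.3.** *If $d\ge4$ and $m\ge3$, then every constant diagonal unitary cocycle is a limit of obstructed cocycles.*

*Proof.* Identify $\mathbb R^{2m}$ with $\mathbb C^m$. Consider the functions
$$C(x)=\operatorname{diag}(e^{2\pi in_1x_1},\dots,e^{2\pi in_mx_1}),\qquad n_j\in\mathbb Z.$$
The constants $C(Tx)C(x)^{-1}$ are dense among diagonal unitary matrices. Unitary conjugacies preserve both distances and obstructedness. So it suffices to approximate the constant cocycle $I$.

Since $\pi_4(\mathrm{SU}(m))=0$ for $m\ge3$, there is a homotopy
$$g_t\colon(B^4,\partial B^4)\to(\mathrm{SU}(m),I),\qquad g_0=I,\quad g_1=I_{m-2}\oplus g.$$
Given $\varepsilon>0$, choose $\ell$ such that $\|g_t-g_s\|<\varepsilon$ whenever $|t-s|\le1/\ell$.

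Embed $B^4$ in $\mathbb T^4$ so that its translates by $n(\alpha_1,\dots,\alpha_4)$, for $0\le n\le\ell$, are disjoint. Let $Y=B^4\times\mathbb T^{d-4}$, and regard $G$ and $g_t$ as functions of the first four coordinates.

Let $h_\tau$ act on $\mathbb C^{m-2}$ by multiplying real parts by $e^\tau$ and imaginary parts by $e^{-\tau}$, where $\tau>0$. The symplectic cocycle
$$
B(x)=h_\tau\oplus G(x)
$$
acts isometrically on $\mathbb C^2$, so $\mathbb C^2$ is its center. The mapping torus of the center restricts to $\mathcal G$ over a subtorus $\mathbb T^5\subset\mathbb T^{d+1}$. By Lemma 6.2, $B$ is obstructed.

Define a continuous unitary function $C$ by
$$C(T^nx)=g_{1-n/\ell}(x)^{-1}\qquad(x\in Y,\ 1\le n\le\ell),$$
and $C=I$ elsewhere. For $\tau=0$, the cocycle $C(Tx)B(x)C(x)^{-1}$ takes the value
$$g_{1-(n+1)/\ell}(y)^{-1}\,g_{1-n/\ell}(y)$$
at $T^ny$, for $y\in Y$ and $0\le n<\ell$, and the value $I$ elsewhere. It is therefore $\varepsilon$-close to $I$. For small $\tau>0$ it is obstructed and $2\varepsilon$-close to $I$. ∎

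*Proof of Main Theorem 1.1(b).* Take a small constant $c$ as in Lemma 5.1. By Lemma 6.3, the constant cocycle $A_{c,0}=S(c)$ is a limit of obstructed cocycles. By Lemma 5.2, there are functions $f_0$ arbitrarily close to $c$ for which $A_{f_0,0}$ is obstructed.

By Proposition 2.1, $A_{f,E}$ fails to be uniformly hyperbolic for all $(f,E)$ in a neighborhood of $(f_0,0)$. By (1.2), $E\in\Sigma_f$ for all such pairs. ∎

*Proof of Corollary 1.4.* If $d\le3$ or $m\le2$, combine Theorem 1.2 with Lemma 6.1. Otherwise, combine Proposition 2.1 with Lemma 6.3, noting that cocycles near $I$ are homotopic to a constant. ∎

**Remark 6.4.** For the skew-shift $T(x,y)=(x+\alpha,y+x)$ of $\mathbb T^2$, with $\alpha$ irrational, $\widehat X$ is a $3$-manifold whose second cohomology has no torsion. The first part of the proof of Lemma 6.1 gives $c_1(\widehat{\mathbb E^c})=0$, so this bundle is trivial. By Theorem 1.3, Cantor spectrum is generic for the skew-shift on strips of every width.
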